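\documentclass[a4paper,12pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\e{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\newcommand{\Q}{\mathcal Q}
\newcommand{\NN}{\mathcal N}
\newcommand{\Sch}{\mathfrak S}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}

\begin{document}
\title[The BO flow for stationary data]{On the flow map of the Benjamin--Ono equation for stationary data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for any $0\le s<1/2$ and any measure preserving flow on a probability space $\Omega$, the Benjamin--Ono equation is globally $C^0$--well-posed on $H^{-s}(\Omega)+L^{2-2s}(\Omega)$, with bounds which are uniform in time. When $\Omega$ is the circle, this space is $H^{-s}(\T)$ and we recover the theorem of G\'erard, Kappeler and Topalov. The general case includes quasi-periodic data in $L^2(\T^d)$, for any $d$ and any frequency vector, and stationary random data of finite variance. The range of $s$ is sharp, and for $s>0$ the exponent $2-2s$ can be replaced by no other. The proof rests on a priori bounds and a stability estimate for periodic solutions which do not depend on the period.
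\end{abstract}

\keywords{Benjamin--Ono equation, well-posedness, quasi-periodic data, stationary random data, Lax operator}
\maketitle
\tableofcontents

\section{Introduction}\label{intro}

We study real valued solutions of the Benjamin--Ono (BO) equation
\begin{equation}\label{BO}
\partial_t u=H\partial_x^2u-\partial_x(u^2)\,,\qquad x\in\R\,,\ t\in\R\,,
\end{equation}
where $H$ is the Hilbert transform, with symbol $-i\,{\rm sign}(\xi)$.

For periodic data the Cauchy problem is well understood. Molinet \cite{Mol} solved it in $L^2(\T)$, $\T=\R/2\pi\Z$. G\'erard, Kappeler and Topalov \cite[Theorem 1]{GKT1} proved that for $0\le s<1/2$ the solution map extends continuously to $H^{-s}(\T)$, and that the $H^{-s}$ norm is controlled by an integral. This fails for $s=1/2$ \cite{GKT2}, but survives a logarithmic correction of that endpoint \cite{GT}. Killip, Laurens and Vi\c san \cite{KLV} obtained the range $s<1/2$ by another method, which also applies to $H^{-s}(\R)$.

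Our aim is to remove periodicity from the theorem of \cite{GKT1}, keeping both the range of $s$ and the bounds for all times, and assuming no decay. We retain only the fact that the datum is sampled along a measure preserving flow.

By a \emph{flow} we mean a standard probability space $\Omega$, with expectation $\E$, together with a jointly measurable, measure preserving action $(\tau_x)_{x\in\R}$ of $\R$. It need not be ergodic. A function $f$ on $\Omega$ has the samples $f_\omega(x):=f(\tau_x\omega)$. The main examples are a circle, a torus $\T^d$ with $\tau_x\theta=\theta+x\alpha$, and the path space of a stationary process. Let $D$ be the self-adjoint operator on $L^2(\Omega)$ defined by $f\circ\tau_x=e^{ixD}f$, and let $H^\sigma(\Omega)$ be the associated scale of real Sobolev spaces, with norms $\|\la D\ra^\sigma f\|_{L^2(\Omega)}$. We denote by $C_b^\infty(\Omega)$ the space of real measurable functions whose samples form a bounded subset of $C_b^\infty(\R)$. Convolution along the flow shows that it is dense in every $H^\sigma(\Omega)$ and in $L^q(\Omega)$, $1\le q<\infty$. Hence all these spaces embed into its dual and may be added. For $0\le s<1/2$ we set $p:=2-2s$ and
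\begin{equation}\label{defX}
\begin{gathered}
X^{-s}(\Omega):=H^{-s}(\Omega)+L^{p}(\Omega)\,,\\
\Q(u):=\inf\big\{\|v\|_{H^{-s}}^2+\|w\|_{L^p}^p\,:\,u=v+w\big\}\,.
\end{gathered}
\end{equation}
This is a Banach space, in which $u_n\to0$ if and only if $\Q(u_n)\to0$. Note that $X^0(\Omega)=L^2(\Omega)$ and that, by the Sobolev embedding,
$$
X^{-s}(\T)=H^{-s}(\T)\,.
$$

Smooth data are covered by the following recent result of Wang \cite[Theorems 1.1 and 1.2]{W}.
\begin{itemize}
\item[(S1)] For any real $f\in C_b^\infty(\R)$, equation \eqref{BO} has a unique solution $t\mapsto\mathcal S^tf$ in $C^\infty(\R,C_b^\infty(\R))$ with datum $f$. The maps $\mathcal S^t$ form a group and commute with translations.
\item[(S2)] Let $\mathcal B\subset C_b^\infty(\R)$ be bounded and $T>0$. Then the sets $\mathcal S^t\mathcal B$, $|t|\le T$, are uniformly bounded in $C_b^\infty(\R)$, and $\mathcal S^t$ is continuous on $\mathcal B$ for the topology of $C^\infty_{\rm loc}$. If $f,g\in\mathcal B$ agree on $[y-R,y+R]$, $R\ge1$, then $|\mathcal S^tf(y)-\mathcal S^tg(y)|\le C_{\mathcal B,T}R^{-1}$ for $|t|\le T$.
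\end{itemize}
For $f\in C_b^\infty(\Omega)$, the formula $\mathcal S(t,f)(\omega):=(\mathcal S^tf_\omega)(0)$ therefore defines an element of $C_b^\infty(\Omega)$ with samples $\mathcal S^tf_\omega$. It is continuous in $t$ with values in $L^\infty(\Omega)$, and we call it the \emph{classical solution}. For rough data we use the notions of \cite{GKT1}.

\begin{definition}\label{defsol}
A curve $\mathcal S(\cdot,v_0)\in C(\R,X^{-s}(\Omega))$ is the solution with datum $v_0$ if $\mathcal S(\cdot,f_n)$ converges to it, locally uniformly in time, whenever $f_n\in C_b^\infty(\Omega)$ and $f_n\to v_0$ in $X^{-s}(\Omega)$. Equation \eqref{BO} is globally $C^0$--well-posed on $X^{-s}(\Omega)$ if every datum has a solution and $\mathcal S:X^{-s}(\Omega)\to C([-T,T],X^{-s}(\Omega))$ is continuous for every $T>0$.
\end{definition}

Here is the main result.

\begin{theorem}\label{T1}
For any flow $\Omega$ and any $0\le s<1/2$, the Benjamin--Ono equation is globally $C^0$--well-posed on $X^{-s}(\Omega)$. The maps $\mathcal S(t,\cdot)$ form a group and preserve the mean. Furthermore, there is a constant $C_s$, independent of $\Omega$, such that
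\begin{equation}\label{bound}
C_s^{-1}\Q(v_0)\le\Q(\mathcal S(t,v_0))\le C_s\Q(v_0)\,,\quad\forall t\in\R\,,\ \forall v_0\in X^{-s}(\Omega)\,.
\end{equation}
For $s=0$ the $L^2$ norm is conserved.
\end{theorem}

\begin{remark}
$(i)$ By \eqref{bound}, $v\mapsto\sup_t\Q(\mathcal S(t,v))$ is an integral which is comparable to $\Q$. For $\Omega=\T$ we thus recover \cite[Theorem 1]{GKT1}.\\
$(ii)$ The range of $s$ cannot be enlarged. By \cite[Theorem 2]{GKT2} there are smooth data, tending to $0$ in $H^{-1/2}(\T)$, whose solutions do not tend to $0$ as distributions at all times of any given interval.
\end{remark}

\begin{corollary}\label{C1}
$(i)$ For any $d\ge1$ and any frequency vector $\alpha\in\R^d$, the equation for quasi-periodic functions $u(t,\theta+x\alpha)$ is globally $C^0$--well-posed on $L^2(\T^d)$.\\
$(ii)$ Let $v_0\in L^2(\Omega)$, so that its samples form a stationary process of finite variance, and let $u=\mathcal S(\cdot,v_0)$. Then for almost every $\omega$, the function $u(t,\tau_x\omega)$ solves \eqref{BO} on $\R^2$ in the sense of distributions, with datum $v_0(\tau_x\omega)$.
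\end{corollary}

One might expect Theorem \ref{T1} to hold on $H^{-s}(\Omega)$ itself. This is false for $s>0$. In fact, the second summand in \eqref{defX} is forced.

\begin{theorem}\label{T2}
Let $\Omega=\T\times[0,1]$, with $\tau_x$ translating the first factor. Let $0<s<1/2$ and $1\le q\le\infty$, $q\ne2-2s$. For any $T>0$ there are classical solutions whose data tend to $0$ in $Y:=H^{-s}(\Omega)+L^q(\Omega)$, but which do not tend to $0$ in $C([-T,T],Y)$. This applies in particular to $Y=H^{-s}(\Omega)$, which is the case $q\ge2$.
\end{theorem}

\noindent
We add three comments on how these results compare with earlier ones.
\begin{itemize}
\item[1.] For quasi-periodic data, local theories were developed in \cite{AA}, \cite{P}, \cite{Sc}. Global well-posedness was proved in \cite[Theorem 1.5]{W} on $H^m(\T^d)$, for integers $m>d/2+10$. Corollary \ref{C1} needs no derivative, and Theorem \ref{T1} admits all data with $\sum_n\la\alpha\cdot n\ra^{-2s}|\widehat v_0(n)|^2<\infty$. No smallness or Diophantine condition is imposed.
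\item[2.] The global theory on the line in \cite{W} requires six bounded derivatives, and its bounds grow in time. The samples of our data may be distributions whose local norms are unbounded on $\R$. For instance, Theorem \ref{T1} applies to every stationary random distribution whose spectral measure integrates $\la\xi\ra^{-2s}$ for some $s<1/2$. White noise just fails this condition.
\item[3.] We do not treat positive regularity, nor an analogue of the logarithmic endpoint of \cite{GT}. Almost periodicity in time, which holds on the circle \cite{GKT1}, is false for general flows \cite[Theorem 1.6]{W}.
\end{itemize}

\smallskip
\noindent
{\em Outline of proofs.} We work on circles of arbitrary length, with normalized measure, and prove an a priori bound and a stability estimate whose constants do not depend on the length. They are stated in Section \ref{uniform} (Theorem \ref{T3}) and proved in Sections \ref{part1} and \ref{part2}. Birkhoff coordinates are not used. In Section \ref{transfer} the estimates are carried over to any flow by periodizing long pieces of the samples. This is the only place where (S2) enters the estimates. Section \ref{proofs} contains the proofs of the results above.

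\smallskip
\noindent
{\em Related work.} The relation between the Lax operator and the shift, and the generating function $h$ below, are taken from G\'erard and Kappeler \cite{GK}. The dynamics enters through the identity behind G\'erard's explicit formula \cite{G}. Perturbation determinants were used for a priori bounds by Killip, Vi\c san and Zhang \cite{KVZ} and, for \eqref{BO}, by Talbut \cite{Tal}. The scheme of combining weak stability with a conserved control of high frequencies is that of \cite{KLV}. Wang \cite{W} also works on long circles and recovers the potential by testing the Lax operator on localized vectors. For the KdV equation, Killip, Murphy and Vi\c san \cite{KMV} constructed the flow of white noise on the line. The specific difficulty here is that a bound on $\Q$ gives no lower bound on the Lax operator which is uniform in the period, so that the usual perturbation series diverge. We deal with this by counting ranks, as in Birman--Schwinger arguments.

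\smallskip
\noindent
{\em Notation.} We write $\|\cdot\|_q$ for $L^q$ norms with respect to a probability measure, $\|\cdot\|=\|\cdot\|_2$, and $\la f|g\ra=\E f\bar g$. The Schatten norms are denoted by $\|\cdot\|_{\Sch_q}$. In Sections \ref{uniform}--\ref{transfer} we fix $0<s<1/2$, so that $1<p<2$. The constants in $\lesssim$ and $\simeq$ depend only on $s$.

\section{Estimates which are uniform in the period}\label{uniform}

We first replace $\Q$ by a local functional. Fix a real, even, smooth function $\chi$, supported in $[-1/2,1/2]$ and equal to $1$ on $[-1/4,1/4]$. The operator $\chi_\kappa:=\chi(D/\kappa)$ is a convolution along the flow, and is bounded on $L^q(\Omega)$ uniformly in $\kappa$ and $q$. Let $\Psi_\kappa(a):=\min(a^2,\kappa|a|)$. Then $\Psi_\kappa(a+b)\le4\Psi_\kappa(a)+4\Psi_\kappa(b)$, and splitting $f$ at height $\kappa$ gives
\begin{equation}\label{orlicz}
\E\Psi_\kappa(f)\simeq\inf\{\|a\|^2+\kappa\|z\|_1\,:\,f=a+z\}\,.
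\end{equation}
With $K$ and $\kappa$ ranging over $\{1,2,4,\dots\}$, we define
$$
\NN_K(u):=\sum_{\kappa\ge K}\kappa^{p-2}\,\E\Psi_\kappa(\chi_\kappa u)\,.
$$

\begin{lemma}\label{Lnorm}
For any flow and any $u\in C_b^\infty(\Omega)$, one has $\NN_1(u)\simeq\Q(u)$.
\end{lemma}

\begin{proof}
Let $u=v+w$. We have $\sum_\kappa\kappa^{p-2}\|\chi_\kappa v\|^2\lesssim\|v\|_{H^{-s}}^2$. By \eqref{orlicz}, $\E\Psi_\kappa(\chi_\kappa w)\lesssim\E\Psi_\kappa(w)$, and $\sum_\kappa\kappa^{p-2}\Psi_\kappa(w)\lesssim|w|^p$. Hence $\NN_1(u)\lesssim\Q(u)$.

The converse follows the $J$-method of real interpolation. Put $O_\kappa:=\E\Psi_\kappa(\chi_\kappa u)$. Split $\chi_\kappa u$ at height $\kappa$ and apply $\chi_{2\kappa}$ to both parts. This gives $\chi_\kappa u=a_\kappa+z_\kappa$, where $a_\kappa$ has spectrum in $[-\kappa,\kappa]$, $\|a_\kappa\|^2+\kappa\|z_\kappa\|_1\lesssim O_\kappa$, and $z_\kappa=0$ for large $\kappa$. Set
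$$
w_\kappa:=\chi_{\kappa/2}(a_{2\kappa}-a_\kappa)=\chi_{\kappa/2}(z_\kappa-z_{2\kappa})\,,\qquad v_\kappa:=a_{2\kappa}-a_\kappa-w_\kappa\,.
$$
Then $u=a_1+\sum v_\kappa+\sum w_\kappa$ and
$$
\|v_\kappa\|^2+\|w_\kappa\|^2+\kappa\|w_\kappa\|_1\lesssim O_\kappa+O_{2\kappa}\,.
$$
Since $v_\kappa$ has spectrum in $\kappa/8\le|\xi|\le2\kappa$, we get $\|a_1+\sum v_\kappa\|_{H^{-s}}^2\lesssim\NN_1(u)$. Let $\Sigma:=\sum\kappa^{p-2}(w_\kappa^2+\kappa|w_\kappa|)$. For any $M>0$ we have pointwise
$$
\sum_{\kappa\le M}|w_\kappa|\lesssim M^{1-p/2}\Sigma^{1/2}\,,\qquad\sum_{\kappa>M}|w_\kappa|\le M^{1-p}\Sigma\,.
$$
The choice $M=\Sigma^{1/p}$ yields $\|\sum w_\kappa\|_p^p\lesssim\E\Sigma\lesssim\NN_1(u)$.
\end{proof}

Let $\T_\ell:=\R/\ell\Z$, viewed as a flow with the measure $dx/\ell$. The next theorem is the core of the paper.

\begin{theorem}\label{T3}
{\sc (Uniform estimates.)} Let $\ell\ge2\pi$, and let $u$, $u'$ be smooth solutions of \eqref{BO} on $\T_\ell$.\\
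$(i)$ For any dyadic $K\ge1$, any real smooth $g$ and any $t\in\R$,
$$
\NN_K(u(t))\lesssim K^{p-2}\|g\|^2+\Q(u(0)-g)\,.
$$
$(ii)$ For any $\kappa\ge1$, $T>0$ and $\eta>0$ there is $C=C(s,\kappa,T,\eta)$, independent of $\ell$, $u$, $u'$, such that for $|t|\le T$,
$$
\|\chi_\kappa(u(t)-u'(t))\|_1\le\eta\big(1+\Q(u(0))+\Q(u'(0))\big)+C\Q(u(0)-u'(0))\,.
$$
\end{theorem}

We now recall the integrable structure. Set $\e:=2\pi/\ell\le1$, $\xi_j:=j\e$ and $e_j:=e^{i\xi_jx}$. The Hardy space $H_+\subset L^2(\T_\ell)$ has the orthonormal basis $(e_j)_{j\ge0}$, and $\Pi$ is the projector onto it. For $u$ real and smooth, the Lax operator
$$
L_u:=D-T_u\,,\qquad T_uf:=\Pi(uf)\,,
$$
is self-adjoint on $H_+$, with compact resolvent $R_u(\lambda):=(L_u-\lambda)^{-1}$. The shift $Sf:=e_1f$ satisfies
\begin{equation}\label{shift}
S^*S=I\,,\qquad SS^*=I-\la\cdot|1\ra1\,,\qquad S^*L_uS=L_u+\e\,.
\end{equation}
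The following result is due to G\'erard \cite{G}. It is stated in this form, for any period, in \cite[Lemma 2.1]{W}.

\begin{proposition}\label{PG}
For any smooth solution $u$ on $\T_\ell$ and any $t\in\R$, there is a unitary operator $W$ on $H_+$ such that
$$
W1=1\,,\qquad WL_{u(t)}W^*=L_{u(0)}\,,\qquad WSW^*=e^{-it\e^2}Se^{-2it\e L_{u(0)}}\,.
$$
\end{proposition}

Let $\beta_j$ be the spectral measure of $L_u$ for the vector $e_j$. By Proposition \ref{PG}, $\beta_0$ is conserved, and hence so are the quantities
$$
G_\kappa(u):=\int\frac{\nu^2}{\nu^2+\kappa^2}\,d\beta_0(\nu)\,,\qquad\kappa\ge1\,.
$$
They are nonincreasing in $\kappa$.

\smallskip
\noindent
{\em Ideas of the proof of Theorem \ref{T3}.} By \eqref{shift}, the resolvent and its shifted copy differ by an operator of rank one. We use this identity three times. Its trace expresses a function of $\beta_0$ as a perturbation determinant, which bounds $G_\kappa$ from above. Its iterates show that $\beta_0$ controls the measures $\beta_j$, and these determine the Fej\'er means of $u$. Finally, it allows us to compare the vectors $We_j$ for two solutions, by induction on $j$.

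\section{Uniform estimates. Part 1}\label{part1}

In this section we prove the following two-sided bound. Since $G_\kappa$ is conserved, it implies Theorem \ref{T3}$(i)$.

\begin{proposition}\label{P1}
For real smooth $u$, $g$ on $\T_\ell$ and dyadic $K\ge1$,
$$
\NN_K(u)\lesssim\int_K^\infty\kappa^{p-1}G_\kappa(u)\,d\kappa\lesssim K^{p-2}\|g\|^2+\Q(u-g)\,.
$$
Moreover, $G_\kappa(u)\lesssim\kappa^{-p}\Q(u)$ for $\kappa\ge1$.
\end{proposition}

We drop the index $u$ when possible. Thus $R=R_u$, whereas $R_0$ is the resolvent of $D$. For $\lambda\notin\R$ put $m_\lambda:=R(\lambda)1$ and $h(\lambda):=\la m_\lambda|1\ra$. Note that ${\rm Im}\,h(\lambda)={\rm Im}\,\lambda\,\|m_\lambda\|^2\ne0$.

\begin{lemma}\label{Lschur}
For $\lambda\notin\R$,
\begin{equation}\label{schur}
R(\lambda)=SR(\lambda-\e)S^*+\frac{\la\cdot|m_{\bar\lambda}\ra}{h(\lambda)}\,m_\lambda\,.
\end{equation}
If $\lambda=i\kappa-\theta$ with $0\le\theta\le\kappa$, then
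\begin{equation}\label{smallm}
\|S^*m_\lambda\|^2+\|S^*m_{\bar\lambda}\|^2\lesssim\kappa^{-2}G_\kappa\,,
\end{equation}
and $|h(\lambda)|\ge1/(2\kappa)$ provided that $G_\kappa\le c_0$, where $c_0>0$ is an absolute constant.
\end{lemma}

\begin{proof}
For $f\in H_+$, the vector $R(\lambda)f-\la f|m_{\bar\lambda}\ra m_\lambda/h(\lambda)$ is orthogonal to $1$, so it has the form $Sg$. Applying $S^*(L-\lambda)$ and using \eqref{shift}, we find $(L+\e-\lambda)g=S^*f$. This is \eqref{schur}.

Next, $m_\lambda+\lambda^{-1}=\lambda^{-1}LR(\lambda)1$. As $|\nu-\lambda|^2\simeq\nu^2+\kappa^2$ for real $\nu$, we get $\|m_\lambda+\lambda^{-1}\|^2\lesssim\kappa^{-2}G_\kappa$, and likewise for $\bar\lambda$. The remaining claims follow from $S^*1=0$ and $|\lambda|\le\sqrt2\kappa$.
\end{proof}

For $\kappa\ge1$ we introduce
$$
\Lambda:=(D+\kappa)^{-1/2}\,,\qquad B(u):=\Lambda T_u\Lambda\,,\qquad\Theta_\kappa(u):=\e\Tr\min\big(B(u)^2,|B(u)|\big)\,.
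$$

\begin{lemma}\label{LTheta}
One has $\Theta_\kappa(u)\lesssim\kappa^{1-p}\Q(u)$ and
$$
\int_K^\infty\kappa^{p-2}\Theta_\kappa(u)\,d\kappa\lesssim K^{p-2}\|g\|^2+\Q(u-g)\,.
$$
\end{lemma}

\begin{proof}
Since $\e\le\kappa$, a comparison of sums with integrals gives
$$
\e\|B(v)\|_{\Sch_2}^2\lesssim\sum_{\xi\in\e\Z}b_\kappa(\xi)|\widehat v(\xi)|^2\,,\qquad b_\kappa(\xi):=\frac{\log(2+|\xi|/\kappa)}{\kappa+|\xi|}\lesssim\frac1\kappa\,.
$$
Fix $q:=(1+p)/2\in(1,p)$. We use the Kato--Seiler--Simon inequality $\|f\,a(D)\|_{\Sch_r}\le\|f\|_r\|(a(\xi_j))_j\|_{\ell^r}$, $r\ge2$, which follows by interpolation between $r=2$ and $r=\infty$ (cf. \cite[Theorem 4.1]{Si}). Applied to $|w|^{1/2}\Lambda$ with $r=2q$, it yields $\e\|B(w)\|_{\Sch_q}^q\lesssim\kappa^{1-q}\|w\|_q^q$.

The singular values of a sum satisfy $\mu_{2n}(B_1+B_2)\le\mu_n(B_1)+\mu_n(B_2)$, $n\ge0$. Hence the trace in the definition of $\Theta_\kappa$ is $\lesssim\|B_1\|_{\Sch_2}^2+\|B_2\|_{\Sch_q}^q$ whenever $B(u)=B_1+B_2$. Write $u=g+v+w$ and split $w$ at height $\kappa$. We obtain
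$$
\Theta_\kappa(u)\lesssim\frac{\|g\|^2}{\kappa}+\sum_\xi b_\kappa(\xi)|\widehat v(\xi)|^2+\kappa\,\E\min\Big(\frac{|w|^2}{\kappa^2},\frac{|w|^q}{\kappa^q}\Big)\,.
$$
Because $1<p<2$, we have $b_\kappa(\xi)\lesssim\kappa^{1-p}\la\xi\ra^{p-2}$ and $\int_1^\infty\kappa^{p-2}b_\kappa(\xi)d\kappa\lesssim\la\xi\ra^{p-2}$. Because $q<p<2$, the minimum is at most $|w|^p\kappa^{-p}$, and its integral against $\kappa^{p-1}d\kappa$ is $\lesssim|w|^p$. Both claims follow, the first with $g=0$.
\end{proof}

The operator $B=B(u)$ need not be small. We split it as $B=B^\flat+B^\sharp$, where $B^\flat:=B\,\mathbf 1_{[-1/4,1/4]}(B)$. Then
\begin{equation}\label{split}
\|B^\flat\|_{\Sch_2}^2+\|B^\sharp\|_{\Sch_1}+\rank B^\sharp\lesssim\e^{-1}\Theta_\kappa(u)\,.
\end{equation}
For $\lambda=i\kappa-\theta$, $\theta\ge0$, the bounded diagonal operator $A:=\Lambda^2(D-\lambda)$ has entries of modulus at least $1/\sqrt2$. Therefore
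\begin{equation}\label{inverse}
R(\lambda)=\Lambda(A-B)^{-1}\Lambda\,,\qquad\|(A-B')^{-1}\|\le5\quad\text{if }\|B'\|\le1/2\,.
\end{equation}
The first inverse exists since $L-\lambda$ is an isomorphism from $H^{1/2}\cap H_+$ onto its dual.

\begin{lemma}\label{Lupper}
For $\kappa\ge1$ one has $G_\kappa(u)\lesssim\kappa^{-1}\Theta_\kappa(u)$.
\end{lemma}

\begin{proof}
The operator $R-R_0=RT_uR_0$ is of trace class. Let $d(\lambda)$ be its trace. The rank one term in \eqref{schur} has trace $h'(\lambda)/h(\lambda)$. Subtracting \eqref{schur} for the zero potential, we get $h'(\lambda)/h(\lambda)+1/\lambda=d(\lambda)-d(\lambda-\e)$. We integrate from $i\infty$, where $-\lambda h(\lambda)\to1$ and $d\to0$, and find
\begin{equation}\label{logh}
\log|\kappa h(i\kappa)|={\rm Re}\int_0^\e d(i\kappa-\theta)\,d\theta\,.
\end{equation}
The term of first order in $u$ does not contribute to \eqref{logh}, since
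$$
\int_0^\e\Tr(R_0T_uR_0)(i\kappa-\theta)\,d\theta=\E u\int_0^\infty\frac{d\xi}{(\xi-i\kappa)^2}=\frac{i\,\E u}{\kappa}\,.
$$
At $\lambda=i\kappa-\theta$, put $R^\flat:=\Lambda(A-B^\flat)^{-1}\Lambda$. Then
\begin{align*}
R-R_0-R_0T_uR_0={}&(R-R^\flat)-\Lambda A^{-1}B^\sharp A^{-1}\Lambda\\
&+\Lambda A^{-1}B^\flat A^{-1}B^\flat(A-B^\flat)^{-1}\Lambda\,.
\end{align*}
The operator $R-R^\flat$ has norm at most $6/\kappa$ and rank at most $\rank B^\sharp$. By \eqref{split} and \eqref{inverse}, each of the three terms thus has trace norm $\lesssim\Theta_\kappa/(\e\kappa)$. Hence $-\log|\kappa h(i\kappa)|\lesssim\Theta_\kappa/\kappa$. On the other hand,
$$
-\log|\kappa h(i\kappa)|\ge1-|\kappa h(i\kappa)|\ge\int\Big(1-\frac{\kappa}{\sqrt{\nu^2+\kappa^2}}\Big)d\beta_0\ge\frac12G_\kappa\,.\qedhere
$$
\end{proof}

We turn to the lower bound. Given $\kappa\ge1$, let $J:=\lceil\kappa/\e\rceil$. Then $\kappa\le J\e\le2\kappa$, and $0\le\xi_j\le\kappa$ for $0\le j<J$.

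\begin{lemma}\label{Lwaves}
For any $M\ge\kappa$,
$$
\frac1J\sum_{j<J}\int\frac{(\nu-\xi_j)^2}{(\nu-\xi_j)^2+M^2}\,d\beta_j(\nu)\lesssim G_M\,.
$$
\end{lemma}

\begin{proof}
The left hand side is at most $1$, so we may assume $G_M\le c_0$. Put $r_j:=(\xi_j-iM)^{-1}$ and
$$
\Gamma_j(\zeta):=M^{-1}{\rm Im}\,\zeta-2{\rm Re}(\bar r_j\zeta)+|r_j|^2\,.
$$
This function is Lipschitz on $\C$ with constant $3/M$. For any probability measure $\beta$ on $\R$,
\begin{align*}
\Gamma_j\Big(\int\frac{d\beta}{\nu-iM}\Big)&=\int\Big|\frac1{\nu-iM}-r_j\Big|^2d\beta\\
&\simeq\frac1{M^2}\int\frac{(\nu-\xi_j)^2}{(\nu-\xi_j)^2+M^2}\,d\beta\,.
\end{align*}
So we must bound the average of $\Gamma_j(\la R(iM)e_j|e_j\ra)$ by $G_M/M^2$. Let $\lambda_n:=iM-\xi_n$. Iterating \eqref{schur} gives
$$
\la R(iM)e_j|e_j\ra=h(\lambda_j)+\sum_{n<j}\frac{\la e_{j-n}|m_{\bar\lambda_n}\ra\la m_{\lambda_n}|e_{j-n}\ra}{h(\lambda_n)}\,.
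$$
Taking for $\beta$ the translate of $\beta_0$ by $\xi_j$, we see that $\Gamma_j(h(\lambda_j))\simeq G_M/M^2$. For the remaining terms we sum first over $j$. By Cauchy--Schwarz and Lemma \ref{Lschur}, the sum of their moduli is at most
$$
\sum_{n<J}\frac{\|S^*m_{\lambda_n}\|\,\|S^*m_{\bar\lambda_n}\|}{|h(\lambda_n)|}\lesssim\frac{JG_M}{M}\,.
$$
The Lipschitz bound for $\Gamma_j$ completes the proof.
\end{proof}

For $x\in\T_\ell$, consider the unit vector $k_x:=J^{-1/2}\sum_{j<J}e^{-i\xi_jx}e_j$. The function
$$
F_\kappa u(x):=\la T_uk_x|k_x\ra=\la(D-L_u)k_x|k_x\ra
$$
is the Fej\'er mean of $u$, with multiplier $(1-|\xi|/(J\e))_+$. We have $\chi_\kappa=\rho(D)F_\kappa$, where $\rho(\xi):=\chi(\xi/\kappa)/(1-|\xi|/(J\e))$. As $\rho(\kappa\,\cdot)$ is uniformly bounded in $H^1(\R)$, the kernel of $\rho(D)$ is uniformly bounded in $L^1(\R)$. For any bounded operator $Z$, averaging in $x$ gives
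\begin{equation}\label{average}
\E\la Zk_x|k_x\ra=\frac1J\sum_{j<J}\la Ze_j|e_j\ra\,,\qquad\E\|Zk_x\|^2=\frac1J\sum_{j<J}\|Ze_j\|^2\,.
\end{equation}
The same holds for unbounded $Z$ with the $e_j$ in its domain. Let $f_M$ be the odd function on $\R$ given by $f_M(\nu)=\min(\nu,(2M-\nu)_+)$ for $\nu\ge0$.

\begin{lemma}\label{Lfejer}
For $M\ge2\kappa$, write $F_\kappa u=a+z$ with $a(x):=\la(D-f_M(L_u))k_x|k_x\ra$. Then
$$
\|a\|^2\lesssim M^2G_M\,,\qquad\|z\|_1\lesssim\int_M^\infty G_{M'}\,dM'\,.
$$
\end{lemma}

\begin{proof}
By \eqref{average}, $\|a\|^2\le J^{-1}\sum_j\int|f_M(\nu)-\xi_j|^2d\beta_j$. Since $|f_M(\nu)-\xi_j|\le\min(|\nu-\xi_j|,2M)$, Lemma \ref{Lwaves} gives the first bound. Next, $|\nu-f_M(\nu)|\le2(|\nu|-M)_+$, so that
$$
\|z\|_1\le2\int_M^\infty\frac1J\sum_{j<J}\beta_j\big(\{|\nu|>M'\}\big)\,dM'\,.
$$
If $|\nu|>M'\ge2\kappa$, then $|\nu-\xi_j|\ge M'/2$, and Lemma \ref{Lwaves} applies again.
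\end{proof}

\noindent
{\em Proof of Proposition \ref{P1}.} The upper bounds follow from Lemmas \ref{LTheta} and \ref{Lupper}. By \eqref{orlicz} and Lemma \ref{Lfejer} with $M=2\kappa$,
$$
\E\Psi_\kappa(\chi_\kappa u)\lesssim\kappa^2G_{2\kappa}+\kappa\int_{2\kappa}^\infty G_M\,dM\lesssim\kappa\int_\kappa^\infty G_M\,dM\,.
$$
Multiply by $\kappa^{p-2}$ and sum over dyadic $\kappa\ge K$. Since $p>1$, this gives the lower bound. \hfill$\square$

\section{Uniform estimates. Part 2}\label{part2}

In this section we prove Theorem \ref{T3}$(ii)$. The first step is to compare resolvents in the Hilbert--Schmidt norm per unit length.

\begin{lemma}\label{Lres}
For real smooth $u$, $u'$ on $\T_\ell$ and $1\le M\le\kappa$,
$$
\e\|R_u(iM)-R_{u'}(iM)\|_{\Sch_2}^2\lesssim\kappa^{1-p}\Q(u)+\kappa^2\Q(u-u')\,.
$$
\end{lemma}

\begin{proof}
Take $\lambda=i\kappa$ in \eqref{inverse}, and split $B:=B(u)$ and $\widetilde B:=B(u'-u)$ as in \eqref{split}. Up to an operator of rank at most $r:=2\rank B^\sharp+\rank\widetilde B^\sharp$, the difference $R_u(i\kappa)-R_{u'}(i\kappa)$ equals
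$$
\Lambda\big[(A-B^\flat)^{-1}-(A-B^\flat-\widetilde B^\flat)^{-1}\big]\Lambda\,.
$$
The Hilbert--Schmidt norm of this operator is at most $25\kappa^{-1}\|\widetilde B^\flat\|_{\Sch_2}$. By the resolvent identity, $Z:=R_u(iM)-R_{u'}(iM)$ equals
$$
\big(I+i(M-\kappa)R_u(iM)\big)\big(R_u(i\kappa)-R_{u'}(i\kappa)\big)\big(I+i(M-\kappa)R_{u'}(iM)\big)\,,
$$
and the outer factors have norm at most $\kappa$. Thus $Z=Z_1+Z_2$ with $\rank Z_1\le r$ and $\|Z_2\|_{\Sch_2}\lesssim\kappa\|\widetilde B^\flat\|_{\Sch_2}$. Since $\|Z\|\le2$ and $\mu_{n+r}(Z)\le\mu_n(Z_2)$, we get $\|Z\|_{\Sch_2}^2\le4r+\|Z_2\|_{\Sch_2}^2$. By \eqref{split}, $\e\|Z\|_{\Sch_2}^2\lesssim\Theta_\kappa(u)+\kappa^2\Theta_\kappa(u-u')$, and we conclude by Lemma \ref{LTheta}.
\end{proof}

Now let $u$, $u'$ be two smooth solutions, and fix $t$ and $\kappa\ge1$. Let $J$ be as in Section \ref{part1}. We write $L$, $R$, $G_M$ for the objects attached to $u(0)$, and $W$ for the operator of Proposition \ref{PG}. Primes refer to $u'$. The vectors $\varphi_j:=We_j$ are orthonormal and satisfy
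\begin{equation}\label{recursion}
\varphi_0=1\,,\qquad\varphi_{j+1}=e^{-it\e^2}Se^{-2it\e L}\varphi_j\,.
\end{equation}
Set $\delta^2:=J^{-1}\sum_{j<J}\|\varphi_j-\varphi_j'\|^2$ and $\Delta_M:=\e^{1/2}\|R(iM)-R'(iM)\|_{\Sch_2}$.

\begin{lemma}\label{Lstab}
For any $M\ge\kappa$,
$$
\delta^2\lesssim(G_M+G_M')^{1/2}+\frac\kappa M+|t|\kappa^{1/2}M^2\Delta_M\,.
$$
\end{lemma}

\begin{proof}
As $\delta^2\le4$, we may assume $G_M,G_M'\le c_0$. Let $\lambda=iM$ and
$$
Y:=\lambda^2R'(\lambda)R(\lambda)\,,\qquad b_j:=\la Y\varphi_j|\varphi_j'\ra\,.
$$
We show that $b_j$ is close to $\la\varphi_j|\varphi_j'\ra$ and varies slowly with $j$.

Since $-\lambda R(\lambda)=I-LR(\lambda)$ is a normal contraction,
$$
|b_j-\la\varphi_j|\varphi_j'\ra|\le\|LR(\lambda)\varphi_j\|+\|L'R'(\lambda)\varphi_j'\|\,.
$$
The spectral measure of $L$ for $\varphi_j$ is that of $L_{u(t)}$ for $e_j$. We apply Lemma \ref{Lwaves} to $u(t)$ and $u'(t)$ and use the conservation of $G_M$. This gives
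\begin{equation}\label{step1}
|b_0-1|+\frac1J\sum_{j<J}|b_j-\la\varphi_j|\varphi_j'\ra|\lesssim(G_M+G_M')^{1/2}+\frac\kappa M\,.
\end{equation}

Next, \eqref{shift} and \eqref{schur} give, with all resolvents taken at $\lambda$ unless indicated,
\begin{gather*}
S^*R'RS=(S^*R'S)(S^*RS)+\la\cdot|S^*m_{\bar\lambda}\ra S^*m'_\lambda\,,\\
S^*RS=R(\lambda-\e)+h(\lambda)^{-1}\la\cdot|S^*m_{\bar\lambda}\ra S^*m_\lambda\,,
\end{gather*}
and the same for $S^*R'S$. Moreover $\|R(\lambda-\e)-R(\lambda)\|\le\e/M^2$. By Lemma \ref{Lschur} it follows that
$$
S^*YS=Y+E_1+E_2\,,\qquad\|E_1\|\lesssim\e/M\,,\qquad\|E_2\|_{\Sch_1}\lesssim G_M+G_M'\,.
$$
Put $\psi_j(\theta):=e^{-2it\theta L}\varphi_j$ and $\psi_j'(\theta):=e^{-2it\theta L'}\varphi_j'$. For each $\theta$ these are two orthonormal families. By \eqref{recursion}, $b_{j+1}=\la S^*YS\psi_j(\e)|\psi_j'(\e)\ra$. Since $L'Y-YL=\lambda^2(R-R')$, we obtain
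$$
b_{j+1}-b_j=\la(E_1+E_2)\psi_j(\e)|\psi_j'(\e)\ra+2it\lambda^2\int_0^\e\la(R-R')\psi_j(\theta)|\psi_j'(\theta)\ra\,d\theta\,.
$$
Orthonormality now yields
\begin{align*}
\sum_{j<J}|b_{j+1}-b_j|&\le J\|E_1\|+\|E_2\|_{\Sch_1}+2|t|M^2\e J^{1/2}\|R-R'\|_{\Sch_2}\\
&\lesssim\frac\kappa M+G_M+G_M'+|t|\kappa^{1/2}M^2\Delta_M\,.
\end{align*}
Together with \eqref{step1}, this bounds $\delta^2=2J^{-1}\sum_{j<J}(1-{\rm Re}\la\varphi_j|\varphi_j'\ra)$ as claimed.
\end{proof}

\noindent
{\em Proof of Theorem \ref{T3}$(ii)$.} Let $2\kappa\le M_0\le M_1\le M_2$ and $f:=f_{M_0}$. By Lemma \ref{Lfejer} and Proposition \ref{PG},
$$
F_\kappa u(t)(x)=\la Dk_x|k_x\ra-\la f(L)Wk_x|Wk_x\ra+z(x)\,,\qquad\|z\|_1\lesssim\int_{M_0}^\infty G_M\,dM\,,
$$
and similarly for $u'$. We subtract and use \eqref{average}, $|f|\le M_0$ and $J^{-1}\le\e$. This gives
$$
\|F_\kappa(u(t)-u'(t))\|_1\lesssim\int_{M_0}^\infty(G_M+G_M')\,dM+M_0\delta+\e^{1/2}\|f(L)-f(L')\|_{\Sch_2}\,.
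$$
The function $f$ is $1$-Lipschitz and supported in $[-2M_0,2M_0]$, so that
$$
|f(\nu)-f(\nu')|\lesssim M_0^2\,\big|(\nu-iM_0)^{-1}-(\nu'-iM_0)^{-1}\big|\,,\qquad\nu,\nu'\in\R\,.
$$
Comparing matrix elements between eigenbases of $L$ and $L'$, we infer that $\e^{1/2}\|f(L)-f(L')\|_{\Sch_2}\lesssim M_0^2\Delta_{M_0}$.

Set $\mathcal A:=1+\Q(u(0))+\Q(u'(0))$ and $\mathcal D:=\Q(u(0)-u'(0))$. By Proposition \ref{P1}, $G_M+G_M'\lesssim M^{-p}\mathcal A$. By Lemma \ref{Lres},
$$
\Delta_{M_0}+\Delta_{M_1}\lesssim\Delta:=(M_2^{1-p}\mathcal A+M_2^2\mathcal D)^{1/2}\,.
$$
With Lemma \ref{Lstab} at $M=M_1$ and $\chi_\kappa=\rho(D)F_\kappa$, we arrive at
\begin{align*}
\|\chi_\kappa(u(t)-u'(t))\|_1\lesssim{}&M_0^{1-p}\mathcal A+M_0^2\Delta\\
&+M_0\Big(M_1^{-p/2}\mathcal A^{1/2}+\frac{\kappa}{M_1}+T\kappa^{1/2}M_1^2\Delta\Big)^{1/2}\,.
\end{align*}
Choose $M_0$, then $M_1$, then $M_2$ large, depending only on $s,\kappa,T,\eta$. As $\mathcal A\ge1$, the left hand side is then at most $\frac\eta2\mathcal A+C'(\mathcal D^{1/4}+\mathcal D^{1/2})$. Young's inequality bounds this by $\eta\mathcal A+C\mathcal D$. \hfill$\square$

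\section{The solution map on $C_b^\infty(\Omega)$}\label{transfer}

The estimates of Theorem \ref{T3} are affine in the functionals which they involve. They can therefore be averaged over $\Omega$.

\begin{proposition}\label{Ptransfer}
For any flow $\Omega$, statements $(i)$ and $(ii)$ of Theorem \ref{T3} hold for classical solutions $u$, $u'$ on $\Omega$ and $g\in C_b^\infty(\Omega)$, with constants independent of $\Omega$. Classical solutions conserve the mean and the $L^2$ norm.
\end{proposition}

\begin{proof}
Choose cutoffs $\vartheta_\ell\in C_c^\infty((0,\ell))$, equal to $1$ on $[1,\ell-1]$ and bounded in $C_b^\infty(\R)$ uniformly in $\ell\ge2\pi$. For $f\in C_b^\infty(\Omega)$, let $f_{\omega,\ell}$ be the $\ell$-periodic extension of $\vartheta_\ell f_\omega$. It depends linearly on $f$, and is bounded in $C_b^\infty(\R)$ uniformly in $\omega$ and $\ell$. By (S1), $\mathcal S^tf_{\omega,\ell}$ is a smooth solution on $\T_\ell$.

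Fix $t$ and let $u(t)=\mathcal S(t,f)$. By (S2), the functions $\mathcal S^tf_{\omega,\ell}$ are uniformly bounded, and as $\ell\to\infty$,
$$
(\mathcal S^tf_{\omega,\ell})(x)-u(t)(\tau_x\omega)\to0
$$
uniformly in $\omega$ and $x\in[\sqrt\ell,\ell-\sqrt\ell\,]$. Since $\chi_\kappa$ has an integrable kernel, the same holds on $[2\sqrt\ell,\ell-2\sqrt\ell\,]$ after applying $\chi_\kappa$ to both terms. As $\tau_x$ preserves the measure, we deduce that
$$
\E\,\frac1\ell\int_0^\ell\Psi_\kappa\big(\chi_\kappa\mathcal S^tf_{\omega,\ell}\big)\,dx\longrightarrow\E\Psi_\kappa(\chi_\kappa u(t))\,.
$$
These quantities are bounded uniformly in $\kappa$ and $\ell$, and $\sum_\kappa\kappa^{p-2}<\infty$. Hence $\E\,\NN_K(\mathcal S^tf_{\omega,\ell})\to\NN_K(u(t))$, where the functional on the left is computed on $\T_\ell$. The same argument applies to the mean, to the square of the $L^2$ norm, and to $\|\chi_\kappa(u(t)-u'(t))\|_1$.

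Now apply Theorem \ref{T3} to the periodized functions, with $\Q$ replaced by $\NN_1$ according to Lemma \ref{Lnorm}. Take expectations, let $\ell\to\infty$, and use Lemma \ref{Lnorm} on $\Omega$. This changes $\eta$ only by a constant factor. The two conservation laws pass to the limit in the same way.
\end{proof}

\section{Proofs of the main results}\label{proofs}

\noindent
{\em Proof of Theorem \ref{T1}.} First let $0<s<1/2$. Let $f_n\in C_b^\infty(\Omega)$ converge to $v_0$ in $X^{-s}(\Omega)$, and put $u_n:=\mathcal S(\cdot,f_n)$. Given $\eta>0$, choose $n_0$ with $\Q(f_n-f_{n_0})\le\eta$ for $n\ge n_0$, and then $K$ with $K^{p-2}\|f_{n_0}\|^2\le\eta$. Estimate $(i)$ of Proposition \ref{Ptransfer}, with $g=f_{n_0}$, gives $\NN_K(u_n(t))\lesssim\eta$ for all $t$ and all $n\ge n_0$. By Lemma \ref{Lnorm} and $\Psi_\kappa(a)\le\kappa|a|$,
$$
\Q(u_n(t)-u_m(t))\lesssim\eta+\sum_{\kappa<K}\kappa^{p-1}\|\chi_\kappa(u_n(t)-u_m(t))\|_1\,,\qquad n,m\ge n_0\,.
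$$
By estimate $(ii)$, the finite sum tends to $0$ as $n,m\to\infty$, uniformly for $|t|\le T$. So $(u_n)$ is a Cauchy sequence in $C([-T,T],X^{-s}(\Omega))$. Interlacing two approximating sequences shows that the limit depends only on $v_0$. It is the solution in the sense of Definition \ref{defsol}.

If $v_n\to v_0$ in $X^{-s}(\Omega)$, choose $f_n\in C_b^\infty(\Omega)$ within $1/n$ of $v_n$ such that the two solutions stay within $1/n$ of each other on $[-n,n]$. Then $f_n\to v_0$, and hence $\mathcal S(\cdot,v_n)\to\mathcal S(\cdot,v_0)$. This proves well-posedness. The group law and the conservation of the mean extend from classical solutions by continuity. Estimate $(i)$ with $g=0$ and $K=1$, together with Lemma \ref{Lnorm}, gives the upper bound in \eqref{bound} for classical solutions. It passes to the limit since $\Q(u+v)\le2\Q(u)+2\Q(v)$. The lower bound follows by the group law.

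Now let $s=0$, and consider the flow just constructed on $X^{-1/4}(\Omega)\supset L^2(\Omega)$. By Proposition \ref{Ptransfer} and weak lower semicontinuity, $\|\mathcal S(t,v_0)\|\le\|v_0\|$. The group law turns this into an equality. If $v_n\to v_0$ in $L^2(\Omega)$ and $t_n\to t$, then $\mathcal S(t_n,v_n)\to\mathcal S(t,v_0)$ in $X^{-1/4}(\Omega)$, and the $L^2$ norms converge. Hence the convergence holds in $L^2(\Omega)$. So $\mathcal S$ is jointly continuous on $\R\times L^2(\Omega)$, which gives well-posedness. \hfill$\square$

\medskip
\noindent
{\em Proof of Corollary \ref{C1}.} Item $(i)$ is Theorem \ref{T1} for $\Omega=\T^d$ and $s=0$. For $(ii)$, take classical solutions $u_n$ converging to $u$ in $C([-T,T],L^2(\Omega))$ for all $T$, and a jointly measurable version of $u$. By stationarity,
$$
\E\int_{-T}^T\int_\R|u_n-u|^2(t,\tau_x\omega)\,\frac{dx\,dt}{1+x^2}\longrightarrow0\,,
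$$
and similarly at $t=0$. Along a subsequence, the inner integrals tend to $0$ for almost every $\omega$ and all $T$. For $\phi\in C_c^\infty(\R^2)$ one has $H\partial_x^2\phi=O(\la x\ra^{-3})$. We can therefore pass to the limit in the weak form of \eqref{BO}. \hfill$\square$

\medskip
\noindent
{\em Proof of Theorem \ref{T2}.} If $u$ is a smooth solution on $\T$ and $0<\delta\le1$, then $u\otimes\mathbf 1_{[0,\delta]}$ is a classical solution on $\Omega$. We may assume $q\le2$. Let $q'$ be the conjugate exponent. We bound norms in $Y$ from below by means of
\begin{equation}\label{dual}
|\la v|\phi\ra|\le\|v\|_Y\max\big(\|\phi\|_{H^s},\|\phi\|_{q'}\big)\,.
\end{equation}

{\em The case $p<q\le2$.} Take $u(0)=N(\cos Nx+\cos(N+1)x)$ for a large integer $N$, and let $L=L_{u(0)}$. Since $\Pi u(t)=-L_{u(t)}1$, Proposition \ref{PG} gives
$$
\la u(t)|e^{ix}\ra=e^{it}\gamma(t)\,,\qquad\gamma(t):=\la S^*\Pi u(0)\,|\,e^{-2itL}1\ra\,.
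$$
We have $\gamma(0)=0$, $\gamma'(0)=-iN^2/2$ and $|\gamma''|\le4\|LS^*\Pi u(0)\|\,\|L1\|\lesssim N^3$. Hence $|\gamma(c/N)|\gtrsim N$ for a small fixed $c>0$. Take $\delta=N^{-q}$. The square of the $H^{-s}(\Omega)$ norm of the datum is $\simeq\delta N^p$, which tends to $0$. By \eqref{dual} with $\phi=e^{ix}\otimes\mathbf 1_{[0,\delta]}$, the norm in $Y$ at time $c/N$ is $\gtrsim\delta N/\delta^{1/q'}=1$.

{\em The case $1\le q<p$.} Let $\phi_n:=\sum_{k=1}^n\cos kx$, so that $\|\phi_n\|_q=o(n^{1/2})$. The linear solution $\sum_{k=1}^n\cos(kx+k^2t)$ has norm $\simeq n^{1/2}$ in $L^2(\T^2)$ and, by Zygmund's inequality \cite{Z}, in $L^4(\T^2)$. By H\"older's inequality its $L^1(\T^2)$ norm is $\gtrsim n^{1/2}$. Moreover, by the standard energy estimates and Duhamel's formula, $\theta^{-1}\mathcal S(t,\theta\phi_n)$ tends to this linear solution in $L^2(\T)$ as $\theta\to0$. So for any $A>1$ there are a smooth solution $U$ on $\T$ and a time $t_*$ with
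$$
\|U(t_*)\|_q\ge A^2\|U(0)\|_q>0\,.
$$
Take $u(t,x):=NU(N^2t,Nx)$ and $\delta:=(NA\|U(0)\|_q)^{-q}$, with $N$ a large integer. The datum has norm $1/A$ in $L^q(\Omega)$. Choose a trigonometric polynomial $P$ with $\|P\|_{q'}\le1$ and $\la U(t_*)|P\ra\ge\frac12\|U(t_*)\|_q$, and put $\phi:=P(N\cdot)\otimes\mathbf 1_{[0,\delta]}$. At time $t_*/N^2$, the pairing of the solution with $\phi$ is at least $\frac A2\delta^{1/q'}$. Furthermore $\|\phi\|_{q'}\le\delta^{1/q'}$, and
$$
\delta^{-1/q'}\|\phi\|_{H^s}=O(\delta^{1/q-1/2}N^s)=O(N^{(q-p)/2})\to0\,,\qquad N\to\infty\,.
$$
For $N$ large, we have $|t_*|/N^2\le T$, and \eqref{dual} shows that the norm in $Y$ at that time is at least $A/2$. Letting $A\to\infty$ finishes the proof. \hfill$\square$

\end{document}
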